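\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\ad}{\operatorname{ad}}

\title[Modules of subexponential growth]{Graded simple Lie algebras with modules of subexponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be a finitely generated graded-simple Lie algebra, graded by $\Z^n$ with finite dimensional components. We prove that $L$ has a nontrivial module of subexponential growth if and only if it has a proper graded subalgebra whose codimension is bounded uniformly in the degree. Otherwise all nontrivial modules over all central extensions of $L$ grow exponentially. If $L$ has a nonzero invariant form, or if its opposite components are nondegenerately paired by the bracket, it follows that the multiplicities of $L$ are either uniformly bounded or of exponential growth. The rank $n$ is arbitrary and no root system is assumed.
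\end{abstract}

\maketitle

\section{Introduction}

All vector spaces are over the field $\C$ of complex numbers. We fix an integer $n\ge1$ and write $|\alpha|$ for the maximum norm of $\alpha\in\Z^n$. We are concerned with the following Lie algebras.

\begin{definition}\label{def}
A Lie algebra $L=\bigoplus_{\alpha\in\Z^n}L_\alpha$ is a {\bf graded simple Lie algebra of finite type} if it is finitely generated and nonabelian, its only graded ideals are $0$ and $L$, and $\dim L_\alpha<\infty$ for all $\alpha$.

It is {\bf nondegenerate} if there is a finite set $F\subset\Z^n$ such that, for every $\alpha$ and every nonzero $x\in L_\alpha$, one has $[x,L_{\delta-\alpha}]\ne0$ for some $\delta\in F$.
\end{definition}

A graded space is {\bf uniformly bounded} if the dimensions of its components, called its multiplicities, are bounded.

Nondegeneracy holds whenever $L$ has a nonzero invariant form (Lemma \ref{nondeg}). This covers multiloop algebras, the Virasoro-like algebra and its $q$-analogues, and the graded simple algebras attached to symmetrizable Kac--Moody algebras. It also holds for the centerless Virasoro algebras of all ranks and for the vector fields on a torus.

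Mathieu [M1] showed that an irreducible Virasoro module with finite dimensional weight spaces is a highest weight module, a lowest weight module, or a module of the intermediate series. Lu and Zhao [LZ1] proved the same for the twisted Heisenberg--Virasoro algebra of [A]. Similar classifications hold for the higher rank Virasoro algebras [LZ2] and for the vector fields on a torus [BF]. In each case the Lie algebra is uniformly bounded and all the modules have subexponential growth. This leads to the converse question: which Lie algebras can have such small modules at all?

Applied to the adjoint module, this is the problem of the growth of graded simple Lie algebras, which goes back to Kac [K1, K2]. For $n=1$, Mathieu [M2] classified the algebras of polynomial growth. For arbitrary $n$, Iohara and Mathieu [IM] classified those whose components are all $1$-dimensional. Neither result addresses intermediate growth. For $n\ge2$ we know of no general theorem that bounds the multiplicities, even when they are assumed to grow polynomially. Greenfeld [G] constructed simple $\Z$-graded Lie algebras of intermediate growth, but their components are infinite dimensional.

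This paper answers the question for all algebras of Definition \ref{def}. They fall into two classes (Theorem \ref{main}). An algebra of the first class has a proper graded subalgebra $K$ with $L/K$ uniformly bounded, and its coadjoint module grows at most like $\exp(Cr^{n/(n+1)})$. For an algebra of the second class, every nontrivial module over every central extension grows exponentially, whether or not it is a weight module. A nondegenerate algebra lies in the first class exactly when it is uniformly bounded (Theorem \ref{main2}). Thus neither intermediate nor unbounded polynomial growth of the multiplicities occurs for nondegenerate algebras, in any rank.

The proof rests on an inequality for the rank of the bracket between nearly opposite degrees: when word length is doubled, this rank is essentially squared. We use elements $x_i,y_i$ with $[x_i,y_j]=0$ for $i\ne j$, an idea taken from Kac's criteria for infinite growth in [K1]. Those criteria depend on eigenvalues of $[x_i,y_i]$, and here there may be none to use, since $L_0$ can be zero. They are replaced by an argument with three such pairs.

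We do not classify the algebras of the first class or their weight modules. Nor do we prove that the degenerate algebras of the first class have polynomial growth.

The sections are as follows.

Section 2 fixes notation, defines the ranks, and states two known results.

Section 3 proves the statement about three pairs.

Section 4 shows that the ranks are bounded or grow exponentially.

Section 5 relates the ranks to the growth of modules and gives the main results.

\section{Basics}

Throughout, $L$ is a graded simple Lie algebra of finite type and $U=U(L)$. The center and the derived algebra of $L$ are graded ideals, so $L$ is centerless and perfect. The adjoint action of $u\in U$ on $x\in L$ is written $ux$.

Fix homogeneous generators $z_1,\dots,z_m$ of $L$, and an integer $a_0\ge1$ with $|\deg z_i|\le a_0$ for all $i$. A {\bf word} of length $k\ge0$ is a product $z_{i_1}\cdots z_{i_k}\in U$. Let $U^{(r)}$ be the span of the words of length at most $r$. Let $L^{(r)}$ be the span of the elements
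$$[z_{i_1},[z_{i_2},\dots,[z_{i_{k-1}},z_{i_k}]\dots]],\qquad 1\le k\le r,$$
and put $L^{(r)}_\alpha=L^{(r)}\cap L_\alpha$. Then
$$L^{(r)}\subset U^{(r)},\qquad U^{(r)}L^{(s)}\subset L^{(r+s)},\qquad [L^{(r)},L^{(s)}]\subset L^{(r+s)}.$$
Since $L$ is perfect, every $z_i$ is a linear combination of the above elements with $k\ge2$. Hence there is an integer $c_0\ge0$ such that
\begin{equation}\label{perfect}
L^{(r)}_\alpha\subset\sum_{i=1}^m\,[z_i,L^{(r+c_0)}_{\alpha-\deg z_i}]\qquad\text{for all } r,\alpha .
\end{equation}

The {\bf coadjoint module} is the graded dual $L'=\bigoplus_\alpha L_\alpha^*$. The annihilator in $L$ of a graded submodule of $L'$ is a graded ideal. As the components are finite dimensional, $L'$ is therefore generated by any nonzero homogeneous element.

For $\xi\in L_\delta^*$ and $r\ge1$, let $\rho_\xi(r)$ be the maximum over $\alpha\in\Z^n$ of the rank of the bilinear form
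$$L^{(r)}_\alpha\times L^{(r)}_{\delta-\alpha}\to\C,\qquad (x,y)\mapsto\xi([x,y]).$$
The function $\rho_\xi$ is nondecreasing.

\begin{lemma}\label{compare}
Let $\xi,\zeta\in L'$ be homogeneous, with $\xi\neq0$. There is an integer $c\ge1$ such that $\rho_\zeta(r)\le c\,\rho_\xi(r+c)$ for all $r$.
\end{lemma}

\begin{proof}
Since $\xi$ generates $L'$, there is a homogeneous $u\in U$ with $\zeta(x)=\xi(ux)$ for all $x\in L$. By the Leibniz rule, $\zeta([x,y])$ is a fixed linear combination of forms $\xi([wx,w'y])$, where $w,w'$ are words with $\deg w+\deg w'=\deg u$. Take $c$ to bound both the number of these forms and the lengths of the words.
\end{proof}

\begin{lemma}\label{nondeg}
The algebra $L$ is nondegenerate in each of the following cases.

{\rm(a)} There is a nonzero bilinear form on $L$ with $([x,y],w)=(x,[y,w])$ for all $x,y,w\in L$.

{\rm(b)} For all but finitely many $\alpha$, no nonzero element of $L_\alpha$ commutes with $L_{-\alpha}$.
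\end{lemma}

\begin{proof}
Let $0\ne x\in L_\alpha$. Since $L$ is centerless, $[z_i,x]\ne0$ for some $i$.

(a) The homogeneous components of the form are invariant. So we may assume that, for some $\kappa$, we have $(L_\beta,L_\gamma)=0$ unless $\beta+\gamma=\kappa$. The left radical of the form is then a proper graded ideal, hence zero. Thus there is a homogeneous $y$ with $0\ne([z_i,x],y)=(z_i,[x,y])$. Take $F=\{\kappa-\deg z_i\mid 1\le i\le m\}$.

(b) Let $F$ consist of $0$ and the elements $\alpha+\deg z_i$, where $\alpha$ is exceptional and $1\le i\le m$.
\end{proof}

We shall use two known results.

\begin{theorem}[{[Ma]}]\label{mantel}
A graph with $k$ vertices and no triangle has at most $k^2/4$ edges.
\end{theorem}

\begin{theorem}[{[L]}]\label{lang}
A system of polynomial equations over $\C$ in countably many unknowns has a solution if each of its finite subsystems has one.
\end{theorem}

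For the second statement, note that the equations generate a proper ideal. The residue field of a maximal ideal containing it has countable dimension over $\C$, and so equals $\C$.

\section{Triples of bracket maps}

A {\bf bracket map} of degree $\epsilon\in\Z^n$ is a linear map $h:U\otimes U\to L$ such that $h(U_\alpha\otimes U_\beta)\subset L_{\alpha+\beta+\epsilon}$ and
\begin{equation}\label{equiv}
h\big((a\otimes1+1\otimes a)t\big)=[a,h(t)]\qquad(a\in L,\ t\in U\otimes U).
\end{equation}
Homogeneous elements $x,y\in L$ give a bracket map of degree $\deg x+\deg y$, namely
$$h_{x,y}(u\otimes u')=[ux,u'y].$$
For bracket maps $h,h'$ and $s,t\in U\otimes U$, put
$$Q(h,h';s,t)=h'\big((h(s)\otimes1)t\big)+h\big((h'(t)\otimes1)s\big)\in L .$$
This expression is bilinear in $(s,t)$, and $Q(h,h';s,t)=Q(h',h;t,s)$. In Lemma \ref{four} it will appear as a bracket of four elements of $L$.

\begin{lemma}\label{three}
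Let $h_1,h_2,h_3$ be bracket maps, none of which vanishes on the subspace $L\otimes L$ of $U\otimes U$. Then $Q(h_i,h_j;s,t)\ne0$ for some $i\ne j$ and some $s,t$.
\end{lemma}

\begin{proof}
Suppose that $Q(h_i,h_j;s,t)=0$ for all $i\ne j$ and all $s,t$. By \eqref{equiv}, the image of $h_i$ is a nonzero graded ideal. So each $h_i$ is onto.

Let $h_i(t)=0$ and $a\in L$. Choose $j\ne i$ and $s$ with $h_j(s)=a$. Then
$$h_i\big((a\otimes1)t\big)=Q(h_j,h_i;s,t)=0,$$
and \eqref{equiv} gives $h_i((1\otimes a)t)=0$ as well. Thus $\ker h_i$ is a left ideal of $U\otimes U$. The formulas
$$\lambda_i(a)h_i(t)=h_i\big((a\otimes1)t\big),\qquad \mu_i(a)h_i(t)=h_i\big((1\otimes a)t\big)$$
therefore define two commuting graded representations of $L$ on the space $L$, and $\lambda_i+\mu_i=\ad$.

The vanishing of $Q$ now says that $\lambda_i(a)b=-\lambda_j(b)a$ for $i\ne j$ and $a,b\in L$. Using all three maps, we get
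$$\lambda_1(a)b=-\lambda_2(b)a=\lambda_3(a)b=-\lambda_1(b)a .$$
Write $\lambda=\lambda_1$ and $\mu=\mu_1$. Both $\lambda(a)b$ and $\mu(a)b=[a,b]-\lambda(a)b$ are skew-symmetric in $a,b$. Hence
$$\lambda(a)\mu(b)c=\mu(b)\lambda(a)c$$
is skew-symmetric in $b,c$ and in $a,c$. It is then skew-symmetric in $a,b$ too, so that $\lambda(a)\mu(a)=0$ for all $a\in L$.

Fix a nonzero homogeneous $a$. Since $\lambda$ is a graded representation commuting with $\mu(a)$, the set $\{b\in L\mid\lambda(b)\mu(a)=0\}$ is a graded ideal. It contains $a$, so it is $L$. Consequently
$$h_1(b\otimes a)=\lambda(b)\mu(a)h_1(1\otimes1)=0\qquad\text{for all }a,b\in L,$$
contrary to the hypothesis.
\end{proof}

From now on we fix $\delta\in\Z^n$ and a nonzero $\xi\in L_\delta^*$. For $z,z'\in\{z_1,\dots,z_m\}$ put
$$\epsilon(z,z')=\delta-\deg z-\deg z'.$$
Let $\T_R$ be the finite set of tensors $u\otimes u'$, where $u,u'$ are words of length at most $R$. We need the following uniform version of Lemma \ref{three}.

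\begin{theorem}\label{uniform}
There is an integer $R\ge1$ with the following property. Let $z,z'\in\{z_1,\dots,z_m\}$, and let $h_1,h_2,h_3$ be bracket maps of degree $\epsilon(z,z')$ with $\xi(h_i(z\otimes z'))=1$ for $i=1,2,3$. Then $Q(h_i,h_j;s,t)\ne0$ for some $i\ne j$ and some $s,t\in\T_R$.
\end{theorem}

\begin{proof}
There are finitely many pairs $(z,z')$, so we may fix one. Choose homogeneous bases of $U\otimes U$ and of $L$. A triple of homogeneous linear maps $U\otimes U\to L$ of degree $\epsilon(z,z')$ is given by countably many coordinates. Each basis tensor contributes only finitely many of them, because the components of $L$ are finite dimensional.

Consider the conditions \eqref{equiv}, the conditions $\xi(h_i(z\otimes z'))=1$, and the conditions
$$Q(h_i,h_j;s,t)=0\qquad\Big(i\ne j,\quad s,t\in\bigcup_R\T_R\Big).$$
They form a system of polynomial equations in the coordinates. The sets $\T_R$ together span $U\otimes U$, so the system has no solution by Lemma \ref{three}. By Theorem \ref{lang}, some finite subsystem has no solution. Choose $R$ so that $\T_R$ contains all $s,t$ from the equations $Q=0$ of that subsystem.
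\end{proof}

\section{Ranks of the bracket}

In this section we show that $\rho=\rho_\xi$ is bounded or grows exponentially. We first fix some constants. They depend only on $L$, its generators and $\xi$.

Let $R$ be as in Theorem \ref{uniform}, and let $\epsilon$ range over the finitely many values $\epsilon(z,z')$. Choose $R_1\geq 1$ such that
\begin{equation}\label{window}
L_{\epsilon+\deg s}\subset L^{(R_1)}\qquad\text{for all }\epsilon\text{ and all }s\in\T_R .
\end{equation}
Put $R_2=R+R_1$, and choose $D\ge1$ such that
$$\sum_{s\in\T_{R_2}}\dim L_{\epsilon+\deg s}\le D\qquad\text{for all }\epsilon .$$
Finally, let $\mathcal Z$ be a finite nonempty set of homogeneous elements of $L'$ that contains a basis of $L^*_{2\epsilon+\deg s+\deg t}$ for all $\epsilon$ and all $s,t\in\T_R$.

\begin{lemma}\label{orth}
For each $r$ there exist $z,z'\in\{z_1,\dots,z_m\}$, degrees $\alpha,\beta$ with $\alpha+\beta=\epsilon(z,z')$, an integer $k\ge\rho(r)/(2m^2D)$, and elements
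$$x_1,\dots,x_k\in L^{(r+c_0)}_\alpha,\qquad y_1,\dots,y_k\in L^{(r+c_0)}_\beta,$$
such that $\xi([zx_i,z'y_i])=1$ for all $i$, and
\begin{equation}\label{commute}
[U^{(R_2)}x_i,\,U^{(R_2)}y_j]=0\qquad\text{for }i\ne j .
\end{equation}
\end{lemma}

\begin{proof}
Take a pair of degrees at which the rank $\rho(r)$ is attained, and apply \eqref{perfect} to both arguments. This gives a form of rank at least $\rho(r)$ made up of $m^2$ blocks. Each block has the shape
$$B(x,y)=\xi([zx,z'y]),\qquad x\in X=L_\alpha^{(r+c_0)},\quad y\in Y=L_\beta^{(r+c_0)},$$
with $\alpha+\beta=\epsilon(z,z')$. Choose a block $B$ of rank $N\ge\rho(r)/m^2$.

Suppose that $l$ pairs $(x_i,y_i)$ have been found. The elements $x\in X$ with
$$[U^{(R_2)}x,\,U^{(R_2)}y_i]=0\qquad(1\le i\le l)$$
form a subspace $X_l$ of codimension at most $lD$. Define $Y_l\subset Y$ in the same way, using $x_1,\dots,x_l$. The rank of $B$ on $X_l\times Y_l$ is at least $N-2lD$. If $l<N/(2D)$, we can therefore find $x_{l+1}\in X_l$ and $y_{l+1}\in Y_l$ with $B(x_{l+1},y_{l+1})=1$. In this way we reach $k=\lceil N/(2D)\rceil$ pairs.
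\end{proof}

\begin{lemma}\label{four}
Let $x_i,y_i$ be as in Lemma \ref{orth}, and put $h_i=h_{x_i,y_i}$. Fix $s=u\otimes u'$ and $t=w\otimes w'$ in $\T_R$, and set
$$X_{ij}=[ux_i,wx_j],\qquad Y_{ij}=[u'y_i,w'y_j]\qquad(i<j).$$
Then, for $i<j$ and $p<q$,
$$[X_{ij},Y_{pq}]=\begin{cases}Q(h_i,h_j;s,t)&\text{if }(p,q)=(i,j),\\ 0&\text{otherwise.}\end{cases}$$
\end{lemma}

\begin{proof}
Write $a=ux_i$, $b=wx_j$, $c=u'y_p$ and $d=w'y_q$. The Jacobi identity gives
\begin{equation}\label{jac1}
[X_{ij},Y_{pq}]=[[X_{ij},c],d]-[[X_{ij},d],c]
\end{equation}
and, for $e\in\{c,d\}$,
\begin{equation}\label{jac2}
[X_{ij},e]=[[a,e],b]-[[b,e],a].
\end{equation}
By \eqref{window}, the elements $[a,e]$ and $[b,e]$ lie in $L^{(R_1)}\subset U^{(R_1)}$. Hence
\begin{equation}\label{span}
[X_{ij},e]\in U^{(R_2)}x_i+U^{(R_2)}x_j .
\end{equation}

{\it Case 1: $(p,q)\ne(i,j)$.} One of $p,q$ lies outside $\{i,j\}$. Let $e$ be the one of $c,d$ with that index, and let $e'$ be the other. Then $[X_{ij},e]=0$ by \eqref{commute} and \eqref{jac2}. Also $[[X_{ij},e'],e]=0$ by \eqref{commute} and \eqref{span}. So both terms of \eqref{jac1} vanish.

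{\it Case 2: $(p,q)=(i,j)$.} Now $[a,d]=[b,c]=0$, while $[a,c]=h_i(s)$ and $[b,d]=h_j(t)$. By \eqref{jac1} and \eqref{jac2},
$$[X_{ij},Y_{ij}]=[[h_i(s),b],d]+[[h_j(t),a],c].$$
The two summands are $h_j((h_i(s)\otimes1)t)$ and $h_i((h_j(t)\otimes1)s)$.
\end{proof}

\begin{lemma}\label{square}
There is an integer $C\ge1$ such that
$$\rho(2r+C)\ge\rho(r)^2/C\qquad\text{whenever }\rho(r)\ge C .$$
\end{lemma}

\begin{proof}
Assume that $\rho(r)\ge8m^2D$. Take $x_i,y_i$ as in Lemma \ref{orth}, so that $k\ge4$, and put $h_i=h_{x_i,y_i}$.

Join two distinct indices $i,j$ by an edge if $Q(h_i,h_j;s,t)=0$ for all $s,t\in\T_R$. By Theorem \ref{uniform}, the resulting graph has no triangle. By Theorem \ref{mantel}, the number of pairs $i<j$ that are not edges is at least
$$\binom k2-\frac{k^2}4=\frac{k(k-2)}4\ge\frac{k^2}8 .$$
For each such pair there are $s,t\in\T_R$ and $\zeta\in\mathcal Z$ with $\zeta(Q(h_i,h_j;s,t))\ne0$. Put $P=|\T_R|^2|\mathcal Z|$. Then a single choice of $(s,t,\zeta)$ works for a set $E$ of at least $k^2/(8P)$ pairs.

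Form $X_{ij}$ and $Y_{ij}$ with this choice of $s,t$. All the $X_{ij}$ have the same degree, and so do all the $Y_{ij}$. They all lie in $L^{(2r+2c_0+2R)}$. By Lemma \ref{four}, the matrix
$$\big(\zeta([X_{ij},Y_{pq}])\big)_{(i,j),\,(p,q)\in E}$$
is diagonal with nonzero diagonal entries. Therefore
$$\rho_\zeta(2r+2c_0+2R)\ge|E|\ge\frac{\rho(r)^2}{32\,m^4D^2P}.$$
Since $\mathcal Z$ is finite and does not depend on $r$, Lemma \ref{compare} completes the proof.
\end{proof}

\begin{theorem}\label{gap}
Exactly one of the following holds.

{\rm(1)} For every homogeneous $\zeta\in L'$, the function $\rho_\zeta$ is bounded.

{\rm(2)} There is $q_0>1$ such that, for every nonzero homogeneous $\zeta\in L'$, we have $\rho_\zeta(r)\ge q_0^{\,r}$ for all sufficiently large $r$.
\end{theorem}

\begin{proof}
If $\rho$ is bounded, then (1) holds by Lemma \ref{compare}.

Otherwise choose $r_0$ with $\rho(r_0)\ge2C$, where $C$ is as in Lemma \ref{square}. Put $r_{j+1}=2r_j+C$. By induction,
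$$\rho(r_j)\ge C\cdot2^{2^j},\qquad r_j+C=2^j(r_0+C).$$
Given $r\ge r_0+C$, choose $j$ with $2^j(r_0+C)\le r<2^{j+1}(r_0+C)$. Then
$$\rho(r)\ge\rho(r_j)\ge2^{\,r/(2r_0+2C)} .$$
By Lemma \ref{compare} with $\xi$ and $\zeta$ interchanged, (2) holds for any $q_0$ with $1<q_0<2^{1/(2r_0+2C)}$.
\end{proof}

\section{Lie algebras with modules of subexponential growth}

Let $\pi:\widetilde L\to L$ be a central extension with kernel $Z$, where $Z=0$ is allowed. An $\widetilde L$-module $M$ is {\bf nontrivial} if $[\widetilde L,\widetilde L]M\ne0$. For $\widetilde L=L$ this means $LM\ne0$.

Fix lifts $\tilde z_i$ of the generators, homogeneous if the extension is graded. For $v\in M$, let $g_v(r)$ be the dimension of the span of the vectors
$$\tilde z_{i_1}\cdots\tilde z_{i_k}v,\qquad 0\le k\le r.$$
We say that $M$ has {\bf subexponential growth} if $g_v(r)\le e^{o(r)}$ for every $v\in M$.

Suppose that the extension and $M$ are $\Z^n$-graded, and that $v$ is homogeneous. Then
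\begin{equation}\label{ball}
g_v(r)\le(2a_0r+1)^n\max\{\dim M_\mu\mid |\mu-\deg v|\le a_0r\}.
\end{equation}
So a graded module with finite multiplicities $\dim M_\mu\le e^{o(|\mu|)}$ has subexponential growth. In particular this applies to uniformly bounded modules.

\begin{lemma}\label{lower}
Let $M$ be a nontrivial $\widetilde L$-module. There are $v\in M$ and a nonzero homogeneous $\zeta\in L'$ such that $\rho_\zeta(r)\le2g_v(r)$ for all $r$. If $M$ is graded, $v$ can be taken homogeneous.
\end{lemma}

\begin{proof}
Suppose that $\widetilde Lv\subset Zv$ for some vector $v$. For $x,y\in\widetilde L$, write $xv=cv$ and $yv=c'v$ with $c,c'\in Z$. Then $[x,y]v=c'cv-cc'v=0$. Since $M$ is nontrivial, there is thus a vector $v$ with $\widetilde Lv\not\subset Zv$, and it can be taken homogeneous in the graded case.

Choose a linear functional $\eta$ on $M$ that vanishes on $Zv$ but not on $\widetilde Lv$. Then $\pi(x)\mapsto\eta(xv)$ is a well defined nonzero functional on $L$. Let $\zeta\ne0$ be its restriction to a suitable component $L_\gamma$.

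Choose a linear lifting $x\mapsto\tilde x$ from $L^{(r)}$ to the span of the Lie monomials of length at most $r$ in the $\tilde z_i$. For $x\in L^{(r)}_\alpha$ and $y\in L^{(r)}_{\gamma-\alpha}$ we have
$$\zeta([x,y])=\eta(\tilde x\tilde yv)-\eta(\tilde y\tilde xv).$$
The first term depends on $y$ only through $\tilde yv$, and the second depends on $x$ only through $\tilde xv$. So each is a bilinear form of rank at most $g_v(r)$.
\end{proof}

The next estimate is a relative form of the usual count of PBW monomials; compare [S].

\begin{lemma}\label{upper}
Let $K$ be a graded subalgebra of $L$ such that $L/K$ is uniformly bounded. There is a constant $C_1$ such that
$$g_v(r)\le\exp\big(C_1r^{n/(n+1)}\big)\qquad(r\ge1)$$
for every vector $v$ of an $L$-module with $Kv=0$.
\end{lemma}

\begin{proof}
Choose a homogeneous basis $\mathcal B$ of $L$ such that $K$ and each $L^{(r)}$ are spanned by subsets of $\mathcal B$. This is possible because any two flags in $L_\alpha$ have a common adapted basis. For $b\in\mathcal B$, let its length $\ell(b)$ be the least $r$ with $b\in L^{(r)}$. Order $\mathcal B$ so that the elements of $K$ come last.

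Since $[L^{(r)},L^{(s)}]\subset L^{(r+s)}$, reordering a product of basis elements does not increase its total length. So $U^{(r)}v$ is spanned by the images of $v$ under the ordered monomials of total length at most $r$ in the elements of $\mathcal B_0=\mathcal B\setminus K$.

For real $x>0$, let $N(x)$ be the number of $b\in\mathcal B_0$ with $\ell(b)\le x$. Such a $b$ has $|\deg b|\le a_0x$, and $N(x)=0$ for $x<1$. As $L/K$ is uniformly bounded, there is a constant $A$ with $N(x)\le Ax^n$ for all $x>0$. Hence, for $\sigma>0$,
$$\sum_{b\in\mathcal B_0}e^{-\sigma\ell(b)}=\sigma\int_0^\infty N(x)e^{-\sigma x}\,dx\le A\,n!\,\sigma^{-n}.$$
For every $\tau>0$ we have $g_v(r)\le e^{\tau r}\prod_{b\in\mathcal B_0}(1-e^{-\tau\ell(b)})^{-1}$. The logarithm of the right side is
$$\tau r+\sum_{j\ge1}\frac1j\sum_{b\in\mathcal B_0}e^{-j\tau\ell(b)}\le\tau r+A\,n!\,\tau^{-n}\sum_{j\ge1}j^{-n-1}.$$
Now take $\tau=r^{-1/(n+1)}$.
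\end{proof}

These two lemmas and Theorem \ref{gap} give the main results.

\begin{theorem}\label{main}
Let $L$ be a $\Z^n$-graded simple Lie algebra of finite type. Exactly one of the following holds.

{\rm(I)} There is a proper graded subalgebra $K$ of $L$ such that $L/K$ is uniformly bounded. The coadjoint module $L'$ is generated by a vector $v$ with
$$g_v(r)\le\exp\big(C_1r^{n/(n+1)}\big)$$
for some constant $C_1$.

{\rm(II)} There is $q>1$ such that every nontrivial module over every central extension of $L$ contains a vector $v$ with $g_v(r)\ge q^r$ for all large $r$.

In case {\rm(II)}, no proper graded subalgebra $K$ has $L/K$ uniformly bounded. Moreover, there is $\theta>0$ with the following property. If $M$ is a nontrivial graded module with finite dimensional components over a graded central extension of $L$, then $\dim M_\mu\ge e^{\theta|\mu|}$ for infinitely many $\mu$. This applies in particular to $M=L$.
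\end{theorem}

\begin{proof}
Suppose that Theorem \ref{gap}(1) holds. The stabilizer
$$K=\{x\in L\mid\xi([x,L])=0\}$$
of $\xi\in L'$ is a graded subalgebra. It is proper because $L$ is perfect. The dimension of $L_\alpha/K_\alpha$ is the rank of $\xi([x,y])$ on $L_\alpha\times L_{\delta-\alpha}$, and so is at most $\sup_r\rho(r)$. The vector $\xi$ generates $L'$ and is killed by $K$. Thus (I) follows from Lemma \ref{upper}.

If Theorem \ref{gap}(2) holds, then Lemma \ref{lower} gives (II) for any $q$ with $1<q<q_0$.

In case (I) the module $L'$ is nontrivial. It has subexponential growth, since $g_w(r)\le g_v(r+s)$ for $w\in U^{(s)}v$. So (I) and (II) exclude each other.

Now assume (II). Let $K$ be a proper graded subalgebra. The module $U\otimes_{U(K)}\C$ induced from the trivial $K$-module is nontrivial, by the PBW theorem. If $L/K$ were uniformly bounded, this module would have subexponential growth by Lemma \ref{upper}, a contradiction.

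Finally, let $M$ be a graded module as in the statement, and take $v$ homogeneous in Lemma \ref{lower}. By \eqref{ball}, for each large $r$ there is $\mu_r$ with $|\mu_r|\le2a_0r$ and $\dim M_{\mu_r}\ge q^{r/2}$. These dimensions tend to infinity, so infinitely many of the $\mu_r$ are distinct. We may take $\theta=(\log q)/(4a_0)$.
\end{proof}

\begin{theorem}\label{main2}
Let $L$ be a nondegenerate $\Z^n$-graded simple Lie algebra of finite type, for instance one with a nonzero invariant form. The following are equivalent.

{\rm(a)} $L$ is uniformly bounded.

{\rm(b)} $L$ has a nontrivial uniformly bounded graded module.

{\rm(c)} $\dim L_\alpha\le e^{o(|\alpha|)}$.

{\rm(d)} Every $L$-module has subexponential growth.

{\rm(e)} Some central extension of $L$ has a nontrivial module of subexponential growth.

If these conditions fail, there is $\theta>0$ such that $\dim L_\alpha\ge e^{\theta|\alpha|}$ for infinitely many $\alpha$.
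\end{theorem}

\begin{proof}
Condition (a) clearly implies (b) and (c), and it implies (d) by Lemma \ref{upper} with $K=0$. Each of (b), (c), (d) implies (e): use \eqref{ball} for (b) and (c), and take the adjoint module for (c) and (d).

Assume (e). By Lemma \ref{lower}, Theorem \ref{gap}(2) fails, so every $\rho_\zeta$ is bounded. Let $F$ be as in Definition \ref{def}, and let $\zeta_1,\dots,\zeta_p$ be a homogeneous basis of $\bigoplus_{\gamma\in F}L_\gamma^*$. For each $\alpha$, the subspace
$$\{x\in L_\alpha\mid\zeta_i([x,L])=0\}$$
has codimension at most $\sup_r\rho_{\zeta_i}(r)$ in $L_\alpha$. By nondegeneracy, these $p$ subspaces intersect in $0$. Hence
$$\dim L_\alpha\le\sum_{i=1}^p\sup_r\rho_{\zeta_i}(r)\qquad\text{for all }\alpha,$$
which is (a).

If (e) fails, then $L$ is in case (II) of Theorem \ref{main}, and the last assertion follows.
\end{proof}

\begin{remark}
Neither nondegeneracy nor simplicity can be dropped from Theorem \ref{main2}.

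For $d\ge2$, the algebra $\operatorname{Der}\C[t_1,\dots,t_d]$ with its usual $\Z$-grading is simple of finite type. It is in case (I) of Theorem \ref{main}, and its multiplicities are unbounded.

Next, let $W$ be the centerless Virasoro algebra. Let $V$ be an irreducible Verma module over $W$, which exists for generic highest weight [KR]. Grade $V$ with its top in degree $0$, and let $V'$ be its graded dual. The natural pairing makes $V\oplus V'\oplus\C$ a Heisenberg algebra, on which $W$ acts by derivations. The semidirect product is finitely generated, and for $k\ne0$ no nonzero element of degree $k$ commutes with the component of degree $-k$. Its multiplicity in degree $k\ne0$ is $1+p(|k|)$, where $p$ is the partition function. So it has intermediate growth.
\end{remark}

\end{document}
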